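\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm,dsfont}
\usepackage[height=22cm,width=16cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmkk}[thm]{Remark}
\newtheorem{hypp}[thm]{Hypotheses}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathds{1}}
\begin{document}

\title{Gelation in the Kinetic Coagulation Equation for Hard Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule \vskip 8pt

\begin{quote}
{\small {\bf Abstract} Loss of mass in finite time is established for the coagulation equation describing particles which fly freely in three-dimensional space and merge with conservation of mass and momentum. The result holds for a class of strictly sublinear kernels which includes that of hard spheres, with or without multiple fragmentation at a bounded rate. For suitable smooth and compactly supported data, every spherically symmetric weak solution loses a fraction of its mass as close to one as desired. Moreover, a dense set of data admits a weak solution which loses mass instantaneously. For hard spheres, mass was previously known to be conserved in the spatially homogeneous case, and only to be non-increasing in the inhomogeneous one.}
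\end{quote}

{\bf Keywords:} Coagulation; Ballistic aggregation; Multiple fragmentation; Gelation; Weak compactness

\vskip 10pt \hrule

\section{Introduction}\label{sec:intro}

Consider particles which move along straight lines, merge when they meet, and may break up spontaneously. Their number density $f=f(t,x,y)$ depends on the time $t\ge 0$, the position $x\in\R^3$, and the pair $y=(m,v)$ formed by the mass and the velocity. It obeys the kinetic coagulation equation with multiple fragmentation
\begin{equation}\label{eq}
\partial_t f+v\cdot\nabla_x f=Q(f):=Q_1(f)-Q_2(f)-Q_3(f)+Q_4(f),
\end{equation}
with
\begin{equation}\label{in}
f(0,x,y)=f_0(x,y)\ge 0 .
\end{equation}
Neither mechanism increases the maximal speed. We take it to be finite and normalize it to one, so that $y$ ranges in $Y=]0,\infty[\times B$, where $B$ is the unit ball of $\R^3$. We write $dy=dm\,dv$ and extend $f$ by zero for $v\notin B$. The merger of $y$ and $y_*$ produces the particle $y\oplus y_*$, this operation and its inverse being
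$$
y\oplus y_*=\Big(m+m_*,\frac{mv+m_*v_*}{m+m_*}\Big),\qquad
y\ominus y_*=\Big(m-m_*,\frac{mv-m_*v_*}{m-m_*}\Big).
$$
The four operators in (\ref{eq}) act at fixed $(t,x)$ and are given by
\begin{align*}
Q_1(f)(y)&=\int_{\{m_*<m/2\}}\Big(\frac{m}{m-m_*}\Big)^3K(y\ominus y_*,y_*)\,f(y\ominus y_*)f(y_*)\,dy_*,\\
Q_2(f)(y)&=f(y)\int_YK(y,y_*)f(y_*)\,dy_*,\\
Q_3(f)(y)&=S(m)f(y),\qquad Q_4(f)(y)=\int_m^\infty\Gamma(m_*,m)f(m_*,v)\,dm_* .
\end{align*}
Here $Q_1$ and $Q_2$ are the gain and the loss due to coagulation, and $K$ is the coagulation kernel. The cube in $Q_1$ is the Jacobian of $y\mapsto y\ominus y_*$. Hence, with $f_*=f(y_*)$,
\begin{equation}\label{weakform}
\int_Y\phi\,(Q_1-Q_2)(f)\,dy=\frac12\int_{Y^2}\tilde\phi\,Kff_*\,dy_*dy,\qquad
\tilde\phi(y,y_*)=\phi(y\oplus y_*)-\phi(y)-\phi(y_*).
\end{equation}
The terms $Q_3$ and $Q_4$ model breakage into fragments which keep the velocity of their parent. Breakage preserves mass because the rate $S$ is tied to the multiple-fragmentation kernel $\Gamma$ by
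\begin{equation}\label{S}
mS(m)=\int_0^m m_*\Gamma(m,m_*)\,dm_* .
\end{equation}
The basic example, used for sprays and for ballistic aggregation \cite{CPY,RV}, is $\Gamma=0$ together with the hard-sphere kernel
\begin{equation}\label{HS}
K(y,y_*)=\big(m^{1/3}+m_*^{1/3}\big)^2\,|v-v_*| .
\end{equation}
Formally, the total mass
$$
M(t)=\int_{\R^3}\int_Y m\,f(t,x,y)\,dydx
$$
is constant. Its decrease through the formation of infinitely large particles is called gelation.

For Smoluchowski's equation, where a particle has neither position nor velocity, mass is conserved when the kernel grows at most linearly \cite{BC}, and gelation takes place for the usual kernels of homogeneity larger than one \cite{EMP}. The kernel (\ref{HS}) has homogeneity $2/3$ in the masses, and accordingly the spatially homogeneous version of (\ref{eq}) with $\Gamma=0$ has global mass-conserving solutions \cite{EM,FM,RV}. When the particles diffuse in space, mass conservation is proved under various assumptions in \cite{CDF,HR}, and recently in \cite{Bouton} for linearly growing kernels in dimension at most two. When their velocity is a prescribed function of their size, transport can even produce mass-conserving solutions, locally in time, for kernels which gel instantaneously in the homogeneous setting \cite{CNV}. Much less is known about (\ref{eq}) itself. For $\Gamma=0$ and a class of kernels containing (\ref{HS}), global weak solutions were constructed by Escobedo, Lauren\c{c}ot and Mischler \cite{ELM}, and renormalized solutions to a related model with binary fragmentation were obtained in \cite{Broizat}. The construction of \cite{ELM} gives $M(t)\le M(0)$. As far as we know, it has remained open since then whether equality holds for hard spheres.

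This note answers the question in the negative. The existence method which Giri, Lauren\c{c}ot and Warnecke \cite{GLW} developed for the homogeneous equation with multiple fragmentation is carried over to (\ref{eq}), and the integrability it provides is shown to be incompatible with mass conservation in a dense converging flow. We work under the following hypotheses.

\begin{hypp}\label{hyp}
(H1) $K(y,y_*)=\sigma(m,m_*)|v-v_*|$, where $\sigma$ is non-negative, continuous and symmetric on $[0,\infty[^2$, and non-decreasing in each variable,\\[5pt]
(H2) $\sigma(m,m_*)\le k_1(1+m+m_*)^\mu$ for some $k_1>0$ and $\mu\in[0,1[$,\\[5pt]
(H3) $\Gamma$ is non-negative and measurable, $\Gamma(m,m_*)=0$ for $m_*>m$, and there is $k_2\ge0$ such that
$$
\int_0^m\Gamma(m,m_*)\,dm_*\le k_2\quad\text{for all } m>0,
$$
(H4) $\sigma(m,m)\ge k_0m^\nu$ for all $m>0$, for some $k_0>0$ and $\nu\in]1/2,1[$.
\end{hypp}

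Note that $S\le k_2$ by (\ref{S}) and (H3). Solutions take their values in the positive cone $X^+$ of
$$
X=\{g\in L^1(\R^3\times Y):\|g\|<\infty\},\qquad \|g\|=\int(1+m)|g|\,dydx .
$$
Integrals written without a domain extend over the whole range of the variables, and $\|\cdot\|_1$ is the norm of $L^1(\R^3\times Y)$. We put $Y_R=]0,R[\times B$ and $f^\sharp(t,x,y)=f(t,x+tv,y)$. For $x\ne0$ we write $\hat x=x/|x|$ and $v^\perp=v-(\hat x\cdot v)\hat x$. A function is called \emph{radial} if it is unchanged when $(x,v)$ is replaced by $(Ox,Ov)$, for every rotation $O$.

Our main result is part (b) of the next theorem.

\begin{thm}\label{main}
Assume (H1)--(H3), and let $f_0\in X^+$ vanish for $|x|>R_0$, for some $R_0>0$.

(a) There is a weak solution to (\ref{eq})-(\ref{in}) in the sense of Definition~\ref{def} below, which is radial if $f_0$ is radial. The mass $M$ of any weak solution is non-increasing.

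(b) Assume also (H4), let $\beta\in]2-2\nu,1[$, and suppose that $f_0$ is radial with
$$
\mathcal E_0=\int m|v|^2f_0\,dydx,\qquad \mathcal J_0=\int(m+m^{1+\beta})\,|x\times v|^2f_0\,dydx<\infty .
$$
There is $C_0>0$, depending only on $k_0$, $\nu$ and $\beta$, such that every radial weak solution satisfies
\begin{equation}\label{gel}
M(T)\le\int m\Big(1+\frac{|x|+T\,\hat x\cdot v}{c}\Big)_+f_0\,dydx+\frac{C_0T^{3/2}}{c}\,(\mathcal E_0\mathcal J_0)^{1/4}
\end{equation}
for all $T>0$ and $c>0$.
\end{thm}

Weak solutions are understood as follows.

\begin{defn}\label{def}
A weak solution to (\ref{eq})-(\ref{in}) is a non-negative measurable function $f$ on $[0,\infty[\times\R^3\times Y$ such that, for all $T>0$ and $R>0$,\\[5pt]
(i) $\sup_{t\in[0,T]}\|f(t)\|<\infty$,\\[5pt]
(ii) $Q_i(f)\in L^1(]0,T[\times\R^3\times Y_R)$ for $1\le i\le4$,\\[5pt]
(iii) for every $t\in[0,T]$,
$$
f^\sharp(t)=f_0+\int_0^tQ(f)^\sharp(s)\,ds\quad\text{a.e. in }\R^3\times Y .
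$$
\end{defn}

Let us illustrate the theorem. The kernel (\ref{HS}) satisfies (H1), (H2) and (H4) with $k_0=k_1=4$ and $\mu=\nu=2/3$. Hypothesis (H3) allows $\Gamma=0$, as well as the possibly singular kernels $\Gamma(m,m_*)=(\alpha+2)S(m)\,m_*^\alpha\,m^{-\alpha-1}$ with $\alpha>-1$ and $S$ bounded. The point of (\ref{gel}) is that its last term is homogeneous of degree $1/2$ in $f_0$, while the mass is homogeneous of degree one. Take for instance a radial function $G\in C_c^\infty(\R^3\times Y)$ with $G\ge0$, $\int mG\,dydx=1$, and
\begin{equation}\label{G}
1\le|x|\le2\quad\text{and}\quad \hat x\cdot v\le-1/2\quad\text{on the support of }G .
\end{equation}
For $\lambda,\varepsilon>0$ let $f_0=G_{\lambda,\varepsilon}$, where $G_{\lambda,\varepsilon}(x,y)=\lambda\varepsilon^{-1}G(x/\varepsilon,y)$. Then $\mathcal E_0$ and $\mathcal J_0$ are fixed multiples of $\lambda\varepsilon^2$ and $\lambda\varepsilon^4$, respectively. For $T=6\varepsilon$ and $c=\varepsilon$ the integral in (\ref{gel}) vanishes, and so
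\begin{equation}\label{seed}
M(0)=\lambda\varepsilon^2,\qquad M(6\varepsilon)\le C_1\lambda^{-1/2}M(0),
\end{equation}
with $C_1$ independent of $\lambda$ and $\varepsilon$. Almost all the mass can thus disappear, in a time as short as we wish, and no smallness condition on $\|f_0\|$ prevents it.

More generally, any net inward momentum leads to gelation when the cloud is dense enough.

\begin{cor}\label{cor1}
Assume (H1)--(H4). Let $g\ge0$ be bounded, radial, and compactly supported in $\R^3\times Y$, with $\int m\,(\hat x\cdot v)\,g\,dydx<0$, and let $f_0=\lambda g$ with $\lambda>0$.

(i) There are $T>0$ and $\kappa>0$ such that, for all sufficiently large $\lambda$, every radial weak solution satisfies $M(T)\le(1-\kappa)M(0)$.

(ii) If $\Gamma=0$, then for each $\lambda$ there is $T_\lambda>0$ such that every weak solution conserves mass on $[0,T_\lambda[$, and $T_\lambda=\infty$ for sufficiently small $\lambda$.
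\end{cor}

Since the data in (\ref{seed}) can be made arbitrarily small and localized, the phenomenon is not confined to symmetric situations.

\begin{cor}\label{cor2}
Assume (H1)--(H4). The initial data which have a weak solution with $M(t)<M(0)$ for all $t>0$ form a dense subset of $X^+$.
\end{cor}

\begin{rmkk}
For the data of Corollary~\ref{cor1}~(i), a global mass-conserving solution would have to break the symmetry of $f_0$, and hence could not be unique. Such solutions are not excluded here. We do not know whether the condition $\nu>1/2$ is optimal, nor what happens for unbounded fragmentation rates.
\end{rmkk}

The proof of Theorem~\ref{main} has two parts. Section~\ref{sec:ex} follows the weak $L^1$ compactness scheme introduced by Stewart \cite{Stewart}, in the form given to it in \cite{GLW}. One estimates the largest number of particles in a small set: coagulation with a frozen partner is a translation, fragmentation is split according to the size of the parent, and Gronwall's inequality closes the estimate. For (\ref{eq}) the constant in that inequality would involve the local density, which is unbounded. We cancel this contribution against the loss term, a use of monotonicity which comes from \cite{ELM,LM}. For (\ref{HS}) and $\Gamma=0$, part (a) is essentially contained in \cite{ELM}.

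The outcome is that $f$ and $Q(f)$ are integrable functions on bounded ranges of masses, so that the centre $x=0$ cannot exert any force on the particles. In Section~\ref{sec:gel} this allows us to use the multiplier $\hat x\cdot v$ of Morawetz \cite{Morawetz}, whose kinetic version appears in \cite{LP}. It shows that only the centrifugal term $m|v^\perp|^2/|x|$ can turn an inward flow around. The main new step, Lemma~\ref{lem:centrifugal}, is that this term is too small to do so. It rests on the dissipation of kinetic energy and of a weighted square of the angular momentum. The latter is obtained by adapting the reflection argument used in \cite{EM,FM} to bound the square of the momentum for even, spatially homogeneous solutions.

\section{Existence}\label{sec:ex}

In this section (H1)--(H3) hold and $f_0\in X^+$ vanishes for $|x|>R_0$.

\subsection{Approximating equations}\label{subs:approx}

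For $n\ge1$ and $g\in L^1(Y)$ let
$$
N(g)=\int_Y|g|\,dy,\qquad K_n[g](y,y_*)=\frac{\min\{\sigma(m,m_*),n\}\,|v-v_*|}{1+N(g)/n},
$$
the denominator being the one used in \cite{DL}. We denote by $Q_1^n(g)$, $Q_2^n(g)$ and $Q^n(g)$ the expressions obtained from $Q_1(g)$, $Q_2(g)$ and $Q(g)$ when $K$ is replaced by $K_n[g]$.

The numerator of $K_n[g]$ is at most $2n$, and $Q_3$ and $Q_4$ have norm at most $k_2$ on $L^1(\R^3\times Y)$ and on $X$. Therefore $Q^n$ is globally Lipschitz continuous on $L^1(\R^3\times Y)$, and each of its four terms has $X$-norm at most $C(n)\|g\|$. In addition, the map $g\mapsto Q^n(g)+(2n^2+k_2)g$ preserves non-negativity. After adding $(2n^2+k_2)f^n$ to both sides of the equation, Picard iteration gives a unique solution $f^n\in C([0,\infty[;L^1(\R^3\times Y))$ to
\begin{equation}\label{trunc}
f^{n\sharp}(t)=f_0+\int_0^tQ^n(f^n)^\sharp(s)\,ds,
\end{equation}
which is non-negative and bounded in $X$ on bounded time intervals. Like the iterates, $f^n(t)$ is radial if $f_0$ is, and it vanishes at distance larger than $t$ from the spatial support of $f_0$.

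We multiply (\ref{trunc}) by $m$ and by $1$, and use (\ref{weakform}), (\ref{S}) and (H3). This shows that $f^n$ conserves mass and that $\|f^n(t)\|_1\le e^{k_2t}\|f_0\|_1$. Hence
\begin{equation}\label{L}
\|f^n(t)\|\le L(T):=e^{k_2T}\|f_0\|,\qquad t\in[0,T],\ n\ge1 .
\end{equation}
From now on $K_n$ stands for $K_n[f^n(t,x,\cdot)]$.

\subsection{Weak compactness}\label{subs:wk}

Coagulation with a given partner is a translation in the variables $(m,mv)$, in which Lebesgue's measure is $m^3dy$. One more power of $m$ compensates for the change of the relative velocity, so we measure sets with $m^4dydx$. Instead of constraining the size of the set as in \cite{GLW}, we penalize it, and define for $A>0$
$$
p^n(A,t)=\sup_{E\subset\R^3\times Y}\int_E\big(f^n(t)-Am^4\big)\,dydx=\int\big(f^n(t)-Am^4\big)_+\,dydx .
$$

\begin{lem}\label{lem:compact}
Let $T>0$ and $R>0$. Then:

(i) the set $\{(1+m)^\mu f^n(t):n\ge1,\ t\in[0,T]\}$ is relatively weakly compact in $L^1(\R^3\times Y)$,

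(ii) the sequence $(K_nf^nf^n_*)$ is relatively weakly compact in $L^1(]0,T[\times\R^3\times Y_R\times Y)$,

(iii) the sequence $(Q^n(f^n))$ is relatively weakly compact in $L^1(]0,T[\times\R^3\times Y_R)$.
\end{lem}

\begin{proof}
Put $h=(f^n-Am^4)_+$ and $E=\{f^n>Am^4\}$. The chain rule along characteristics gives
\begin{equation}\label{chain}
p^n(A,t)\le\int(f_0-Am^4)_+\,dydx+\int_0^t\!\!\int\one_E\,\big(Q_1^n-Q_2^n+Q_4\big)(f^n)\,dydxds .
\end{equation}

We begin with coagulation. Let $m_*<m/2$ and $y'=(m',v')=y\ominus y_*$. Since $m'(v'-v_*)=m(v-v_*)$ and $\sigma(m',m_*)\le\sigma(m,m_*)$, we have
\begin{equation}\label{key}
\Big(\frac m{m'}\Big)^3K_n(y',y_*)\,(m')^4\le m^4K_n(y,y_*).
\end{equation}
In $Q_1^n(f^n)$ we bound $f^n(y')$ by $h(y')+A(m')^4$. We return to the variable $y'$ in the first resulting term and apply (\ref{key}) to the second one. As $h+Am^4\one_E=f^n\one_E$, we get
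$$
\int_Y\one_EQ_1^n(f^n)\,dy\le\int_{\{m_*<m\}}K_n\,\big(h+Am^4\one_E\big)f^n_*\,dy_*dy=\int_{\{m_*<m\}}\one_EK_nf^nf^n_*\,dy_*dy,
$$
where $h$ and $\one_E$ are evaluated at $y$. The coagulation terms in (\ref{chain}) thus contribute at most $-d^n(A,t)$, where
$$
d^n(A,t)=\int_0^t\!\!\int_{\R^3}\int_{\{m<m_*\}}\one_EK_nf^nf^n_*\,dy_*dydxds .
$$

We turn to fragmentation. For $r>0$, the function $\gamma_r(m)=\int_0^r\Gamma(m_*,m)\,dm_*$ is integrable on $]0,\infty[$ by (H3). So $\gamma_r\,dydx$ is a finite measure on $\Omega=\{|x|\le R_0+T\}\times Y$, and it is absolutely continuous with respect to $m^4dydx$. Consequently
$$
\omega(r,\delta):=\sup\Big\{\int_F\gamma_r\,dydx\ :\ F\subset\Omega,\ \int_Fm^4\,dydx\le\delta\Big\}\longrightarrow0\quad\text{as }\delta\to0 .
$$
This modulus takes the place of hypothesis (H5) in \cite{GLW}. At each time $s\le T$, the section of $E$ lies in $\Omega$, and by (\ref{L}) its measure for $m^4dydx$ is at most $L(T)/A$. For any $A_0>0$ we have
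$$
f^n\le A_0r^4\one_{\{m<r\}}+(f^n-A_0m^4)_++f^n\one_{\{m\ge r\}},
$$
and therefore
$$
\int\one_EQ_4(f^n)\,dydx\le A_0r^4\,\omega\big(r,L(T)/A\big)+k_2\,p^n(A_0,s)+\frac{k_2L(T)}r .
$$

Now let $P(A,t)=\sup_{n\ge1}\sup_{s\le t}\{p^n(A,s)+d^n(A,s)\}$ for $t\in[0,T]$. This function is non-increasing in $A$, non-decreasing in $t$, and bounded by $(1+k_2T)L(T)$. We have shown that
$$
P(A,t)\le\int(f_0-Am^4)_+\,dydx+TA_0r^4\,\omega\big(r,L(T)/A\big)+k_2\int_0^tP(A_0,s)\,ds+\frac{k_2TL(T)}r .
$$
We let $A\to\infty$, then $r\to\infty$, and finally $A_0\to\infty$. The limit $P_\infty(t)=\lim_{A\to\infty}P(A,t)$ satisfies $P_\infty(t)\le k_2\int_0^tP_\infty(s)\,ds$, and Gronwall's inequality yields
\begin{equation}\label{P}
\lim_{A\to\infty}P(A,T)=0 .
\end{equation}

(i) For a measurable set $F\subset\R^3\times Y$, $t\le T$, and $A,r>0$,
$$
\int_F(1+m)^\mu f^n(t)\,dydx\le(1+r)^\mu\big(Ar^4|F|+P(A,T)\big)+(1+r)^{\mu-1}L(T).
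$$
With (\ref{P}) this gives uniform integrability. Outside the bounded set $\Omega\cap\{m<r\}$ the integral is at most $(1+r)^{\mu-1}L(T)$. The Dunford--Pettis theorem then gives (i).

(ii) By symmetry in $(y,y_*)$, it is enough to consider the region where $m<m_*$ and $m<R$. There, by (H2),
$$
0\le K_nf^nf^n_*\le\one_EK_nf^nf^n_*+2k_1AR^4(1+R)\,(1+m_*)^\mu f^n_* .
$$
The integral of the first term over this region is at most $P(A,T)$. For fixed $A$, the second term is uniformly integrable and tight by (i), because $Y_R$ has finite measure. Hence (ii) follows from (\ref{P}) and the Dunford--Pettis theorem.

(iii) The restrictions of $Q_1^n(f^n)$ and $Q_2^n(f^n)$ to $\{m<R\}$ are the images of $K_nf^nf^n_*$ under two bounded linear maps from the space in (ii) to the space in (iii), and these maps do not depend on $n$. Since $Q_3$ and $Q_4$ are also bounded and linear, (iii) follows from (i) and (ii).
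\end{proof}

\subsection{Equicontinuity in time}\label{subs:equi}

For $0\le s\le t\le T$ and $R>0$, we deduce from (\ref{trunc}) and (\ref{L}) that
$$
\|f^{n\sharp}(t)-f^{n\sharp}(s)\|_1\le\int_s^t\!\!\int_{\R^3}\int_{Y_R}|Q^n(f^n)|\,dydxd\tau+\frac{2L(T)}R .
$$
By Lemma~\ref{lem:compact}~(iii), the functions $f^{n\sharp}$ are thus equicontinuous from $[0,T]$ to $L^1(\R^3\times Y)$. Free transport preserves Lebesgue's measure and moves points by at most $T$, so by Lemma~\ref{lem:compact}~(i) they take their values in a fixed weakly compact set. We apply the Arzel\`a--Ascoli theorem for the weak topology and a diagonal argument in $T$. This gives a subsequence, not relabelled, and a non-negative $f\in C([0,\infty[;L^1(\R^3\times Y))$ such that
\begin{equation}\label{conv}
f^n(t)\rightharpoonup f(t)\ \text{ in }L^1(\R^3\times Y)\ \text{ for every }t\ge0 .
\end{equation}
By dominated convergence, $f^n\rightharpoonup f$ in $L^1(]0,T[\times\R^3\times Y)$ as well, and $f$ inherits the bound (\ref{L}).

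\subsection{Passing to the limit}\label{subs:limit}

The quadratic terms are local in $(t,x)$, so some strong compactness is needed. We use the velocity averaging lemma of \cite{GLPS} in the following form, see \cite[Section IV]{DL}.

\emph{Let $(g^n)$ and $(\partial_tg^n+v\cdot\nabla_xg^n)$ be relatively weakly compact in $L^1(]0,T[\times\R^3\times\R^3)$, with supports in a fixed bounded set. Then $(\int g^n\,dv)$ is relatively compact in $L^1(]0,T[\times\R^3)$.}

\begin{lem}\label{lem:limit}
For all $T>0$ and $R>0$, the function $Kff_*$ belongs to $L^1(]0,T[\times\R^3\times Y_R\times Y)$, and $K_nf^nf^n_*\rightharpoonup Kff_*$ in this space.
\end{lem}

\begin{proof}
Let $\phi\in L^\infty(Y)$ vanish for large $m$. By Lemma~\ref{lem:compact}, the averaging lemma applies to $g^n=\int\phi f^n\,dm$, whence
\begin{equation}\label{strong}
\int_Y\phi f^n\,dy\longrightarrow\int_Y\phi f\,dy\quad\text{in }L^1(]0,T[\times\R^3).
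\end{equation}
By (\ref{L}) this extends to all $\phi\in L^\infty(Y)$.

Let $q$ be the weak limit of a subsequence of $(K_nf^nf^n_*)$. In view of Lemma~\ref{lem:compact}~(ii), we only have to show that $q=Kff_*$. After a further extraction, $N(f^n)\to N(f)$ a.e. By Egorov's theorem there is a set $Z\subset]0,T[\times\{|x|\le R_0+T\}$, with complement of arbitrarily small measure, on which this convergence is uniform and $N(f)$ is bounded. Fix $r>0$ and $\zeta\in L^\infty(Z)$. We claim that
\begin{equation}\label{product}
\int_Z\zeta\int_{Y_R\times Y_r}\Phi\,f^nf^n_*\,dy_*dydxdt\longrightarrow\int_Z\zeta\int_{Y_R\times Y_r}\Phi\,ff_*\,dy_*dydxdt
\end{equation}
for every $\Phi$ continuous on the closure of $Y_R\times Y_r$. If $\Phi=\phi_1(y)\phi_2(y_*)$, this follows from (\ref{strong}), since both averages are uniformly bounded on $Z$ for large $n$. The general case follows from the Stone--Weierstrass theorem and the same bound.

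Finally, $K_n\to K$ uniformly on $Z\times Y_R\times Y_r$, and $K$ is continuous. Using (\ref{product}) with $K\Phi$ in place of $\Phi$, we find that $q=Kff_*$ a.e. on $Z\times Y_R\times Y_r$. As $Z$ and $r$ are arbitrary and both functions vanish for $|x|>R_0+T$, the lemma is proved.
\end{proof}

\subsection{Existence}\label{subs:exist}

\begin{proof}[Proof of Theorem~\ref{main}~(a)]
The limit $f$ satisfies Definition~\ref{def}~(i). By Lemma~\ref{lem:limit} it satisfies Definition~\ref{def}~(ii), and $Q^n(f^n)\rightharpoonup Q(f)$ in $L^1(]0,T[\times\R^3\times Y_R)$ for all $T$ and $R$. Together with (\ref{conv}), this allows us to let $n\to\infty$ in (\ref{trunc}), which gives Definition~\ref{def}~(iii).

If $f_0$ is radial, so is each $f^n$. Then $f(t)$ coincides a.e. with its average over all rotations, and this average is a radial weak solution. The monotonicity of $M$ is part of Lemma~\ref{lem:test} below.
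\end{proof}

\section{Gelation}\label{sec:gel}

In this section (H1)--(H3) hold, $f_0\in X^+$ vanishes for $|x|>R_0$, and $f$ is an arbitrary weak solution.

\subsection{Test functions}\label{subs:test}

Fix $T>0$. Let $\psi$ and $\vartheta$ be non-negative measurable functions of $(t,x,v)\in[0,T]\times\R^3\times B$. We call the pair $(\psi,\vartheta)$ \emph{admissible} if $\psi$ is bounded on bounded sets and if, for a.e. $(x,v)$, the function $t\mapsto\psi^\sharp(t,x,v)$ is Lipschitz continuous with $\partial_t\psi^\sharp\le\vartheta^\sharp$.

\begin{lem}\label{lem:test}
Let $(\psi,\vartheta)$ be admissible and $0\le s\le t\le T$.

(i) Let $\chi:]0,\infty[\to[0,\infty[$ be bounded and non-decreasing, and put $\phi_R=m\chi(m)\psi\one_{\{m<R\}}$. Then
\begin{align}
\int(\phi_Rf)(t)\,dydx&-\frac12\int_s^t\!\!\int\tilde\phi_R\,Kff_*\,dy_*dydxd\tau\nonumber\\
&\le\int(\phi_Rf)(s)\,dydx+\int_s^t\!\!\int m\chi\vartheta f\,dydxd\tau+\varepsilon_R,\label{test}
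\end{align}
where $\varepsilon_R\to0$ as $R\to\infty$, and $\varepsilon_R=0$ if $\Gamma=0$.

(ii) If $\psi$ is convex in $v$, then
\begin{equation}\label{convex}
\int m(\psi f)(t)\,dydx\le\int m(\psi f)(s)\,dydx+\int_s^t\!\!\int m\vartheta f\,dydxd\tau .
\end{equation}

(iii) The mass $M$ is non-increasing, and $f(t)$ vanishes a.e. for $|x|>R_0+t$.
\end{lem}

\begin{proof}
Assume first that $\psi$ is bounded. The right-hand side of Definition~\ref{def}~(iii) is absolutely continuous in $t$ for a.e. $(x,y)$. We apply the product rule to its product with $\phi_R^\sharp$ and integrate, which is legitimate by Definition~\ref{def}~(ii). The coagulation terms are given by (\ref{weakform}), and the fragmentation terms contribute
$$
\int_s^t\!\!\int\Big(\int_0^m\Gamma(m,m_*)\phi_R(m_*,v)\,dm_*-S(m)\phi_R(m,v)\Big)f\,dydxd\tau .
$$
By (\ref{S}) and the monotonicity of $\chi$, the bracket is non-positive for $m<R$, and at most $mS(m)\|\chi\psi\|_{L^\infty}$ for $m\ge R$. This proves (\ref{test}) with
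$$
\varepsilon_R=\|\chi\psi\|_{L^\infty}\int_0^T\!\!\int_{\{m\ge R\}}mSf\,dydxd\tau,
$$
which tends to zero since $S\le k_2$.

Now let $\chi=1$ and let $\psi$ be convex in $v$. If $m+m_*<R$, then $\tilde\phi_R\le0$ by convexity. Otherwise $\phi_R(y\oplus y_*)=0$, and again $\tilde\phi_R\le0$. Letting $R\to\infty$ in (\ref{test}) gives (\ref{convex}).

The choices $\psi=1$ and $\psi=\min\{1,(|x|-R_0-t)_+\}$, both with $\vartheta=0$, give (iii). In particular $f$ and $Q(f)$ vanish for $|x|>R_0+T$. The above arguments therefore only require $\psi$ to be bounded for $|x|\le R_0+T$, and they apply to every admissible pair.
\end{proof}

\subsection{Dissipation estimates}\label{subs:diss}

In this subsection we make the assumptions of Theorem~\ref{main}~(b), and $f$ is radial. For $x\ne0$, the half-turn about the axis $\R x$ fixes $x$ and maps $v_*$ to $\bar v_*=v_*-2v_*^\perp$. Hence
\begin{equation}\label{sym}
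f(t,x,m_*,\bar v_*)=f(t,x,m_*,v_*).
\end{equation}
This is the only way in which symmetry is used.

\begin{lem}\label{lem:diss}
Let $w(m)=m^{-1}+m^{\beta-1}$. For every $T>0$,
\begin{align}
\int_0^T\!\!\int\frac{mm_*}{m+m_*}\,|v-v_*|^2\,Kff_*\,dy_*dydxdt&\le2\mathcal E_0,\label{energy}\\
\int_0^T\!\!\int\big(w(m)-w(m+m_*)\big)\,m^2|x|^2|v^\perp|^2\,Kff_*\,dy_*dydxdt&\le\mathcal J_0 .\label{angular}
\end{align}
\end{lem}

\begin{proof}
Take $\chi=1$, $\psi=|v|^2$ and $\vartheta=0$ in (\ref{test}). Then $\tilde\phi_R\le0$ everywhere, and $\tilde\phi_R=-mm_*|v-v_*|^2/(m+m_*)$ for $m+m_*<R$. Letting $R\to\infty$ gives (\ref{energy}).

For (\ref{angular}) take $\psi=|x\times v|^2$, which is constant along characteristics, $\vartheta=0$, and $\chi(m)=1+\min\{m,r\}^\beta$ with $r>0$. Then $\phi_R=W(m)|\Lambda|^2$, where
$$
\Lambda=m\,x\times v,\qquad W(m)=\frac{\chi(m)}m\,\one_{\{m<R\}} .
$$
The function $W$ is non-increasing because $\beta<1$. The angular momentum $\Lambda$ is additive under $\oplus$, so that
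$$
\tilde\phi_R=-\big(W(m)-W(m+m_*)\big)|\Lambda|^2-\big(W(m_*)-W(m+m_*)\big)|\Lambda_*|^2+2W(m+m_*)\,\Lambda\cdot\Lambda_* .
$$
Each of these three terms is bounded for $|x|\le R_0+T$ and vanishes if $\min\{m,m_*\}\ge R$. Each is therefore integrable against $Kff_*$, by Definition~\ref{def}~(ii).

The substitution $v_*\mapsto\bar v_*$ changes the sign of $\Lambda_*$. Thus, by (\ref{sym}),
$$
\int_B|v-v_*|\,\Lambda\cdot\Lambda_*\,f_*\,dv_*=\frac12\int_B\big(|v-v_*|-|v-\bar v_*|\big)\,\Lambda\cdot\Lambda_*\,f_*\,dv_* .
$$
The last integrand is non-positive, since
$$
|v-v_*|^2-|v-\bar v_*|^2=-4\,v^\perp\cdot v_*^\perp\quad\text{and}\quad\Lambda\cdot\Lambda_*=mm_*|x|^2\,v^\perp\cdot v_*^\perp .
$$
So the third term of $\tilde\phi_R$ has a non-positive integral. The first two have equal integrals, and (\ref{test}) yields
$$
\int_0^T\!\!\int\big(W(m)-W(m+m_*)\big)|\Lambda|^2\,Kff_*\,dy_*dydxdt\le\mathcal J_0+\varepsilon_R .
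$$
We let $R\to\infty$ and then $r\to\infty$, using Fatou's lemma each time. As $|\Lambda|=m|x||v^\perp|$, this gives (\ref{angular}).
\end{proof}

Per unit mass, large particles collide rarely, and (\ref{energy}) says little about them. The weight $m^\beta$ in (\ref{angular}) makes up for this. It reflects the fact that the angular momenta of the constituents of a large particle mostly cancel.

\begin{lem}\label{lem:centrifugal}
There is $C_0>0$, depending only on $k_0$, $\nu$ and $\beta$, such that for every $T>0$
$$
\int_0^T\!\!\int m\,\frac{|v^\perp|^2}{|x|}\,f\,dydxdt\le C_0\,T^{1/2}(\mathcal E_0\mathcal J_0)^{1/4}.
$$
\end{lem}

\begin{proof}
For $j\in\mathbb Z$ let $I_j=[2^j,2^{j+1}[\times B$ and
$$
\Pi_j(t,x)=\int_{I_j}m|v^\perp|^2f\,dy,\qquad D_j(t,x)=\int_{I_j\times I_j}mm_*|v^\perp|^3ff_*\,dy_*dy .
$$
Since $|v^\perp|\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{PiD}
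\Pi_j^2\le\Big(\int_{I_j}mf\,dy\Big)\Big(\int_{I_j}m|v^\perp|^4f\,dy\Big)\le D_j .
\end{equation}
The vector $(v_*+\bar v_*)/2$ is parallel to $x$, so its distance to $v$ is at least $|v^\perp|$. By (\ref{sym}) and convexity we get, for $k\in\{1,3\}$,
\begin{equation}\label{lower}
\int_B|v-v_*|^kf_*\,dv_*=\int_B\frac{|v-v_*|^k+|v-\bar v_*|^k}2\,f_*\,dv_*\ge|v^\perp|^k\int_Bf_*\,dv_* .
\end{equation}

On $I_j\times I_j$ we have $\sigma(m,m_*)\ge k_02^{j\nu}$ by (H1) and (H4), and $3m/2\le m+m_*\le2^{j+2}$. With $c_\beta=1-(2/3)^{1-\beta}>0$, it follows that
$$
\big(w(m)-w(m+m_*)\big)m^2\ge c_\beta\,w(m)\,m^2\ge c_\beta\,(1+2^{j\beta})\,2^{-j-1}\,mm_*
$$
on this set. We restrict the integrals in (\ref{energy}) and (\ref{angular}) to $I_j\times I_j$, and use (\ref{lower}) with $k=3$ and $k=1$, respectively. Taking (\ref{PiD}) into account, we obtain
$$
\int_0^T\!\!\int\Pi_j^2\,dxdt\le a_j:=\frac{8\mathcal E_0}{k_0}\,2^{j(1-\nu)},\qquad
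\int_0^T\!\!\int|x|^2\,\Pi_j^2\,dxdt\le b_j:=\frac{2\mathcal J_0}{k_0c_\beta}\,\frac{2^{j(1-\nu)}}{1+2^{j\beta}} .
$$

The space dimension now enters, through the identity
$$
\int_{\R^3}\frac{dx}{|x|^2(\varrho^2+|x|^2)}=\frac{2\pi^2}\varrho,\qquad\varrho>0 .
$$
As in the usual proof of Carlson's inequality, the Cauchy--Schwarz inequality gives
$$
\Big(\int_0^T\!\!\int\frac{\Pi_j}{|x|}\,dxdt\Big)^2\le2\pi^2T\inf_{\varrho>0}\Big(\varrho\,a_j+\frac{b_j}\varrho\Big)=4\pi^2T\,(a_jb_j)^{1/2}.
$$
Taking square roots and summing over $j$ proves the lemma with
$$
C_0=\frac{4\pi}{k_0^{1/2}c_\beta^{1/4}}\sum_{j\in\mathbb Z}\Big(\frac{2^{2j(1-\nu)}}{1+2^{j\beta}}\Big)^{1/4}.
$$
The series converges because $0<2-2\nu<\beta$.
\end{proof}

\subsection{Loss of mass}\label{subs:loss}

\begin{proof}[Proof of Theorem~\ref{main}~(b)]
Let $T>0$ and $c>0$. For $x\neq0$ put
$$
\psi(t,x,v)=\big(c+|x|+(T-t)\,\hat x\cdot v\big)_+,\qquad\vartheta(t,x,v)=T\,\frac{|v^\perp|^2}{|x|},
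$$
and let both functions vanish at $x=0$. Then $\psi$ is non-negative, convex in $v$, and bounded on bounded sets. For a.e. $(x,v)$ the line $t\mapsto x+tv$ avoids the origin, and away from the origin
$$
(\partial_t+v\cdot\nabla_x)\big(|x|+(T-t)\,\hat x\cdot v\big)=(T-t)\,\frac{|v^\perp|^2}{|x|}.
$$
Hence $(\psi,\vartheta)$ is admissible. Since $\psi(T,x,v)\ge c$ for $x\ne0$, we infer from (\ref{convex}) and Lemma~\ref{lem:centrifugal} that
$$
cM(T)\le\int m\big(c+|x|+T\,\hat x\cdot v\big)_+f_0\,dydx+C_0T^{3/2}(\mathcal E_0\mathcal J_0)^{1/4},
$$
which is (\ref{gel}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
(i) Choose $c=T$ in (\ref{gel}). The positive part can then be dropped, because $|v|<1$, and we find
$$
M(T)\le M(0)+\lambda\int m\Big(\hat x\cdot v+\frac{|x|}T\Big)g\,dydx+C\,(\lambda T)^{1/2},
$$
with $C$ independent of $\lambda$ and $T$. Fix $T$ so large that the integral is negative. As $M(0)$ is proportional to $\lambda$, the claim follows.

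(ii) There are $m_0>0$ and $A>0$ such that $f_0\le\lambda A\,m^{-3}e^{-m}\one_{\{m\ge m_0\}}$. By (\ref{test}) with $\chi=\psi=1$, $\vartheta=0$ and $R=m_0$, the solution vanishes for $m<m_0$. By (\ref{convex}) with $\psi=(|x-tv|-R_0)_+$ and $\vartheta=0$, it also vanishes for $|x-tv|>R_0$. At a given $(t,x)$ the velocities thus lie in a ball of radius $\alpha(t)=\min\{1,R_0/t\}$. Put
$$
F(t,m)=\lambda A\,m^{-3}e^{-m(1-\Theta(t))},\qquad\Theta(t)=C_2\lambda A\int_0^t\alpha(s)^4\,ds,
$$
where $C_2$ is chosen below.

We show by induction on $k\ge1$ that $f\le F$ a.e. for $m<km_0$. This is clear for $k=1$. Suppose that it holds for some $k$, and let $m_0\le m<(k+1)m_0$. Then $Q_1(f)(y)$ only involves masses in $[m_0,km_0[$. For $m_*<m/2$ the Jacobian in $Q_1$ is at most $8$, and $F(t,m-m_*)F(t,m_*)\le8\lambda A\,m_*^{-3}F(t,m)$. Therefore
$$
Q_1(f)\le8k_1(1+m)\cdot2\alpha\cdot\frac{4\pi}3\alpha^3\cdot8\lambda A\,F\int_{m_0}^\infty\frac{dm_*}{m_*^3}\le C_2\lambda A\,\alpha^4\,mF=\partial_tF
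$$
for a constant $C_2$ depending only on $k_1$ and $m_0$. Definition~\ref{def}~(iii) then gives $f\le F$ for $m<(k+1)m_0$.

If $\Theta(T)\le1$, we thus have $f\le\lambda A\,m^{-3}\one_{\{m\ge m_0\}}$ on $[0,T]$. Since $\mu<1$ and the support in $(x,v)$ is bounded, $(m+m_*)Kff_*$ is integrable on $]0,T[\times\R^3\times Y^2$. We may then use $\phi=m$ in (\ref{weakform}), and mass is conserved on $[0,T]$. The condition $\Theta(T)\le1$ holds for small $T$. It holds for all $T$ when $\lambda$ is small, because $\alpha^4$ is integrable on $]0,\infty[$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
It suffices to approximate a function $g\in X^+$ with bounded support in $x$. Fix $\lambda>C_1^2$, with $C_1$ as in (\ref{seed}). Given $\eta>0$, choose pairwise disjoint balls with centres $x_k$ and radii $14\varepsilon_k$, $k\ge1$, which are contained in $\{|x|<\eta\}$ and satisfy $\sum_k\varepsilon_k^2\le\eta$. Put
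$$
g_k(x,y)=G_{\lambda,\varepsilon_k}(x-x_k,y),\qquad f_0=g\,\one_{\{|x|\ge\eta\}}+\sum_{k\ge1}g_k .
$$
Since $\|g_k\|=\lambda\varepsilon_k^2\|G\|$, we have $f_0\to g$ in $X$ as $\eta\to0$. Let $f$ be a weak solution obtained from the approximations $f^n$ of Section~\ref{sec:ex}.

Fix $k$, and let $u^n$ and $z^n$ be the solutions to (\ref{trunc}) with initial data $g_k$ and $f_0-g_k$, respectively. For $t\le6\varepsilon_k$, it follows from (\ref{G}) and Section~\ref{subs:approx} that $u^n(t)$ vanishes for $|x-x_k|>8\varepsilon_k$, while $z^n(t)$ vanishes for $|x-x_k|<8\varepsilon_k$. As $Q^n$ is local in $x$ and solutions to (\ref{trunc}) are unique, $f^n=u^n+z^n$ on $[0,6\varepsilon_k]$.

Along a further subsequence, $u^n$ and $z^n$ converge as in (\ref{conv}) to weak solutions $u$ and $z$, and $u$ is radial about $x_k$. Thus $f=u+z$ on $[0,6\varepsilon_k]$. On this interval the mass of $z$ does not increase, while $u$ loses mass by (\ref{seed}). Hence $M(6\varepsilon_k)<M(0)$. Since $\varepsilon_k\to0$ and $M$ is non-increasing, $M(t)<M(0)$ for all $t>0$.
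\end{proof}

\begin{rmkk}
The constant $C_0$ does not depend on $\Gamma$, $k_1$ or $\mu$, and Lemma~\ref{lem:centrifugal} only draws on collisions between particles of comparable masses. The loss of mass in (\ref{seed}) is therefore uniform over all fragmentation kernels satisfying (H3), however large $k_2$ may be.
\end{rmkk}

\end{document}
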